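# Disjoint Shortest Paths in Directed Graphs: Polynomial Time for Every Fixed Number of Paths

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study routing problems in which $k$ agents each follow a shortest path through a directed network and their routes interfere. The basic one, $k$ DISJOINT SHORTEST PATHS, was posed by Eilam-Tzoreff in 1998. In general directed graphs, a polynomial-time algorithm was known only for $k=2$. We solve it in time $N^{O(k\log k)}$ on inputs of size $N$, provided that every cycle has positive length. This also improves the exponent $O(k!\,k)$ known for undirected graphs.

The reason is structural: any $k$ shortest paths can be separated recursively by cuts of $O(k\log k)$ arcs, and each cut is described by thresholds on the distances from the sources. This bound is tight. It implies that graphs covered by $k$ shortest paths have treewidth $O(k\log k)$. It also yields polynomial-time algorithms for directed network design with constant total demand, when arcs may be bought several times.

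## 1 Introduction

Consider a few vehicles, robots or data streams that must cross a large network. Each insists on a shortest route, but there may be exponentially many of these, and we wish to coordinate the choices. For example, we may want the routes to

1. be pairwise disjoint;
2. respect a capacity at every junction or link;
3. meet as rarely as possible;
4. overlap as much as possible, so that few links have to be built; or
5. be disjoint after a small total detour.

The first goal is the $k$ DISJOINT SHORTEST PATHS problem. Eilam-Tzoreff [11] showed that it is NP-complete when $k$ is part of the input, solved it for $k=2$ in undirected graphs, and left other fixed values of $k$ and directed graphs open. Lochet [18] settled the undirected case, and Bentert et al. [6] reduced the running time to $n^{O(k!\,k)}$. The problem is W[1]-hard [21, 6], so the exponent must grow with $k$ unless FPT = W[1].

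Less is known for directed graphs. If cycles of length zero are allowed, then the problem contains directed DISJOINT PATHS, which is NP-complete for $k=2$ [16]. When all cycles are positive, Bérczi and Kobayashi [7] solved the case $k=2$, as well as the planar vertex-disjoint case for every fixed $k$. To our knowledge, the general directed problem has remained open for every $k\ge3$; see also [2].

In this paper, we solve it for every fixed $k$. Our plan comes from the work of Demaine, Hajiaghayi and Marx [9] on movement problems. They show that tractability is governed by the width of the minimal solutions. They bound this width by a nested family of small cuts [9, Lemma 3.4], and they find the cheapest solution of small width by dynamic programming. The parts of a solution are kept disjoint by color coding, which needs the solution to be small.

Our solutions are long paths, so we change the plan in one respect: our cuts are thresholds on the distances from the $k$ sources. These distances are known in advance and are defined on the whole input graph. The subproblems therefore occupy disjoint sets of vertices, and their solutions can be joined without conflict.

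Several other ingredients are borrowed. The representation of vertices by distance vectors was used for the undirected problem in [6]. Dynamic programming over boxes with few crossings is familiar from Arora [3]. Cutting with a random radius in a random order is due to Călinescu, Karloff and Rabani [8], and we analyze it with harmonic sums in the manner of [13]. What we add is that these cuts are small for *directed* shortest paths, although directed distances can drop arbitrarily along a single arc.

Section 2 states the result for disjoint paths, and Section 3 states the general version. Section 4 gives consequences for treewidth and network design. Definitions are in Section 5 and proofs in Sections 6–8. Throughout, $N$ is the input size and $k\ge2$.

## 2 Simplified Results

The input of $k$ DISJOINT SHORTEST PATHS is a directed graph with arc lengths and $k$ pairs $(s_i,t_i)$. We ask for pairwise disjoint paths $P_1,\dots,P_k$ such that each $P_i$ is a shortest $s_i$–$t_i$ path.

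**Theorem 2.1.** *In directed graphs with positive integer lengths, both the vertex-disjoint and the arc-disjoint version of $k$ DISJOINT SHORTEST PATHS can be solved in deterministic time $N^{O(k\log k)}$.*

It matters that all agents measure length in the same way.

**Theorem 2.2.** *If each pair has its own positive length function, then the vertex-disjoint problem is NP-hard for $k=2$.*

### 2.1 Applications of Simplified Results

**Example: POSITIVE CYCLES.** Allow arbitrary integer lengths $\ell$, provided that every cycle is positive. On an $n$-vertex graph, the lengths $n\ell-1$ have no negative cycle. Hence we can compute an integer function $p$ such that $n\ell(uv)+p(u)-p(v)\ge1$ for every arc $uv$. These new lengths are positive and define the same shortest paths, so Theorem 2.1 applies. □

**Example: SMALL DETOUR.** Find vertex-disjoint paths of total length at most $\sum_i\operatorname{dist}(s_i,t_i)+\Delta$, where lengths are positive integers. An arc $uv$ of $P_i$ with $\operatorname{dist}(s_i,u)+\ell(uv)>\operatorname{dist}(s_i,v)$ adds at least 1 to the detour, so there are at most $\Delta$ such arcs. Guess them, their paths, and their order.

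Removing them leaves at most $k+\Delta$ disjoint shortest paths with known ends, some possibly single vertices. The guess determines the total length, which we check. Theorem 2.1 then gives time $N^{O((k+\Delta)\log(k+\Delta))}$. □

## 3 Main Results

In the general problem, LOCAL-COST ROUTING, each vertex $v$ has a cost in $\mathbb Z\cup\{\infty\}$. This cost is an arbitrary polynomial-time computable function of which paths use which arcs at $v$. We must choose a shortest path for each pair so that the sum of the vertex costs is minimum.

**Theorem 3.1.** *LOCAL-COST ROUTING with positive integer lengths can be solved in time $N^{O(k\log k)}$.*

The algorithm rests on a bound on the width of all solutions. Informally, a *box* is a set of vertices defined by lower and upper bounds on the distances from the sources. A *box decomposition* splits the vertex set recursively into boxes. Its *width* is the largest number of times the paths cross the boundary of one of its boxes. Let $h(j)=1+\frac12+\dots+\frac1j$, with $h(0)=0$.

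**Theorem 3.2.** *Any $k$ shortest paths in a directed graph with positive lengths have a box decomposition of width at most $60k\,h(k)+12k$.*

The logarithmic factor is necessary, even for arbitrary tree decompositions.

**Theorem 3.3.** *For infinitely many $k$, there is a directed graph with unit lengths that is the union of $k$ unique shortest paths and whose underlying graph has treewidth $\Omega(k\log k)$. Every box decomposition of these paths has width $\Omega(k\log k)$.*

### 3.1 Applications of Main Results

**Example: DISJOINT PATHS.** Give a vertex cost $\infty$ if two paths visit it, and cost 0 otherwise. A path visits $v$ exactly when it uses an arc at $v$ or has $v$ as a terminal, so this cost is local. For arc-disjointness, give $v$ cost $\infty$ if two paths use the same arc leaving $v$. This proves Theorem 2.1. □

**Example: UNDIRECTED GRAPHS.** Replace each edge by two opposite arcs. Any use of an edge is visible at either endpoint, so vertex- and edge-disjointness are both local. We obtain time $N^{O(k\log k)}$ for positive edge lengths. □

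**Example: CONGESTION and FEWEST MEETINGS.** Give a vertex cost $\infty$ when its capacity is exceeded, or charge it the number of pairs of paths that meet there. □

**Example: CHEAPEST DISTANCE PRESERVER.** Arcs have prices, and we want the cheapest subgraph that preserves the distances of $k$ given pairs. Charge each vertex the prices of the used arcs leaving it, counting each arc once. □

## 4 Further Results

### 4.1 Graphs Covered by Shortest Paths

Dumas et al. [10] proved that an unweighted undirected graph has pathwidth $O(3^k)$ if its edges can be covered by $k$ shortest paths, and $O(k\,3^k)$ if its vertices can. Baste et al. [5] improved the first bound to $O(k^4)$. For treewidth, we determine the order of magnitude in both cases.

**Theorem 4.1.** *A graph has treewidth $O(k\log k)$ if*

1. *it is directed or undirected, has positive lengths, and its edges are covered by $k$ shortest paths; or*
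2. *it is undirected and unweighted, and its vertices are covered by $k$ shortest paths.*

*Both bounds are tight.*

### 4.2 Network Design

In NETWORK DESIGN, each arc of a directed graph has a price $c(e)$ and a length $\ell(e)$, both nonnegative integers. Demand $i$, for $1\le i\le k$, asks for $d_i$ paths from $s_i$ to $t_i$. It has an integer weight $\omega_i\ge0$ and, optionally, a length bound $L_i$. Let $y_i(e)$ be the number of its paths that use $e$, and let $\lambda_i=\sum_e\ell(e)y_i(e)$. We minimize
$$\sum_e c(e)\max_i y_i(e)+\sum_i\omega_i\lambda_i$$
subject to $\lambda_i\le L_i$ for the demands that have a bound. In other words, we buy copies of arcs so that each demand has $d_i$ arc-disjoint paths.

Let $D=\sum_i d_i$, given in unary. Let $\Lambda$ be the product of $L_i+1$ over the demands that have a bound.

**Theorem 4.2.** *NETWORK DESIGN can be solved in time $N^{O(kD)}\Lambda^{O(1)}$. If every $d_i=1$, then it can be solved in time $N^{O(k\log k)}\Lambda^{O(1)}$.*

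With unit demands and no lengths, this is DIRECTED STEINER NETWORK, which Feldman and Ruhl [14] solved for fixed $k$. Feldmann and Marx [15] explained their result by the width of minimal solutions.

**Example: TWO-TERMINAL STRONG CONNECTIVITY.** Take $k_1$ paths from $s$ to $t$ and $k_2$ paths from $t$ to $s$, with no lengths. Chitnis et al. [22] gave an $n^{O(k_1)}$ algorithm for $k_2=1$. They showed that the structural property behind it fails for $k_1=k_2=2$, and they left that case unresolved. Theorem 4.2 gives time $N^{O(k_1+k_2)}$ for all $k_1$ and $k_2$. □

**Example: SHALLOW-LIGHT STEINER NETWORK.** Take unit demands and unit lengths, with bounds $L_i\le n$. Babay, Dinitz and Zhang [4] gave an $n^{O(k^4)}$ algorithm for undirected graphs. Theorem 4.2 gives time $N^{O(k\log k)}$ for directed graphs. □

## 5 Model and Definitions

Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ arcs and positive lengths $\ell$. Parallel arcs are allowed, and loops are discarded. We assume that $t_i$ is reachable from $s_i$, and we allow $s_i=t_i$.

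**Definition 5.1.** The $i$th *potential* is
$$\pi_i(v)=\min\{\operatorname{dist}(s_i,v),\ \operatorname{dist}(s_i,t_i)\}.$$

Every arc $uv$ satisfies
$$\pi_i(v)-\pi_i(u)\le\ell(uv). \tag{1}$$
The arc is *$i$-tight* if equality holds. An $s_i$–$t_i$ path is shortest if and only if all its arcs are $i$-tight. The $i$-tight arcs contain no cycle, because lengths are positive.

**Definition 5.2.** A *step* is a pair $(i,e)$ where $e$ is an $i$-tight arc; its *ends* are the ends of $e$. For a set $S$ of steps:

- $S(v)$ is the set of steps of $S$ with an end at $v$.
- $\delta_S(Q)$ is the set of steps of $S$ with exactly one end in $Q\subseteq V$.
- $S$ is a *routing* if, for each $i$, its steps with index $i$ form a shortest $s_i$–$t_i$ path $P_i$. The vertices of these paths are *used*.
- $S$ is *balanced at $v$* if, for each $i$, the number of its steps with index $i$ leaving $v$, minus the number entering $v$, equals $[v=s_i]-[v=t_i]$.

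Because the $i$-tight arcs are acyclic, $S$ is a routing if and only if it is balanced at every vertex. LOCAL-COST ROUTING asks for a routing that minimizes $\sum_v c_v(S(v))$, for given cost functions $c_v$.

**Definition 5.3.** A *box* is a nonempty set of the form $\{v\in V:\pi_i(v)\in I_i\text{ for all }i\}$, where $I_1,\dots,I_k$ are intervals.

A box is determined by the smallest and largest value of each potential on it, so there are at most $n^{2k}$ boxes.

**Definition 5.4.** A *box decomposition* of a routing $S$ is a rooted binary tree of boxes such that

1. the root is $V$;
2. the two children of each internal node partition it; and
3. no leaf contains both ends of a step of $S$.

Its *width* is the maximum of $|\delta_S(Q)|$ over its nodes $Q$. We define a decomposition rooted at another box in the same way.

## 6 Main Algorithm

We first prove Theorem 3.2 and then derive the algorithm. The intuition is as follows. In a box of radius $r$, each path travels a distance of at most $2r$, since its own potential rises at unit speed. By (1), no potential rises faster. So a path crosses a random threshold upward only a constant number of times on average. It can cross downward at most once more than it crosses upward, however steep the drops are.

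Fix a routing $S$ with paths $P_1,\dots,P_k$, and put
$$\beta=10k\,h(k)+2k.$$
Given a *center* $x\in\mathbb R^k$, write $f_a(v)=\pi_a(v)-x_a$ and $\|v\|=\max_a|f_a(v)|$.

A *peeling* consists of a number $\rho>0$ and an ordering $A_1,\dots,A_{2k}$ of the sets $\{v:f_a(v)>\rho\}$ and $\{v:f_a(v)<-\rho\}$, for $1\le a\le k$. The *label* of a vertex $v\in V$ is the least $j$ with $v\in A_j$, or $\infty$ if there is none. Thus the label is $\infty$ exactly when $\|v\|\le\rho$.

**Lemma 6.1.** *Let $Q$ be a box, and let $r$ be the maximum of $\|v\|$ over the used vertices of $Q$. If $r>0$, then there is a peeling with $\rho<r$ for which at most $\beta$ steps of $S$ have an end in $Q$ and ends with different labels.*

*Proof.* For each path $P_i$ that meets $Q$, let its *hull* be the subpath from its first vertex in $Q$ to its last. The hull may leave $Q$ in between. Its length is the increase of $f_i$ along it, which is at most $2r$. At most two steps of $P_i$ have an end in $Q$ without being on the hull. This accounts for the term $2k$, and it remains to count steps on hulls.

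Choose $\rho$ uniformly from $(0,r)$, and independently choose a uniformly random order of $\{1,\dots,k\}$. List the sets $\{f_a>\rho\}$ in this order, followed by the sets $\{f_a<-\rho\}$ in this order. Let
$$U(v)=\{a:f_a(v)>\rho\}.$$
The *upper label* of $v$ is the first element of $U(v)$ in the random order, or "none" if $U(v)$ is empty. Define the *lower label* in the same way from $\{a:f_a(v)<-\rho\}$. These two labels determine the label of $v$.

Consider a hull $v_0,\dots,v_q$ with arc lengths $\ell_1,\dots,\ell_q$, and fix $\rho$ for the moment. Put
$$p_j=|U(v_j)|,\qquad m_j=|U(v_{j-1})\cup U(v_j)|,\qquad u_j=h(m_j)-h(p_{j-1}).$$
The upper label changes at step $j$ exactly when the first element of $U(v_{j-1})\cup U(v_j)$ belongs to only one of the two sets. This is impossible if $m_j=0$. Otherwise its probability over the random order is
$$\frac{m_j-p_{j-1}}{m_j}+\frac{m_j-p_j}{m_j}\ \le\ \bigl(h(m_j)-h(p_{j-1})\bigr)+\bigl(h(m_j)-h(p_j)\bigr).$$
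The right-hand side equals $2u_j+h(p_{j-1})-h(p_j)$. Summing over $j$, the expected number of changes along the hull is at most
$$2\sum_j u_j+h(k). \tag{2}$$

We now average over $\rho$. Let $\phi(z)=h\bigl(|\{a:f_a(v_{j-1})>z\}|\bigr)$. This step function is nonincreasing and goes from $h(k)$ to 0. By (1), every $a\in U(v_{j-1})\cup U(v_j)$ satisfies $f_a(v_{j-1})>\rho-\ell_j$. Hence
$$u_j\le\phi(\rho-\ell_j)-\phi(\rho). \tag{3}$$
The right-hand side is nonnegative, and its integral over all real $\rho$ is $\ell_j\,h(k)$. Therefore $\mathbb E[u_j]\le\ell_j\,h(k)/r$. Since $\sum_j\ell_j\le2r$, the expectation of (2) is at most $5h(k)$.

For lower labels, traverse the hull backward and replace each $f_a$ by $-f_a$. By (1), these functions also rise by at most the length of each traversed arc, so the same bound holds. The expected number of label changes on all hulls is thus at most $10k\,h(k)$, and some peeling does no worse. □

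One peeling adds $O(k\log k)$ steps to the boundary of a box. To stop these additions from accumulating, we place the center at the median of the existing boundary, in the spirit of the balanced-separator recursion for treewidth [20].

*Proof (of Theorem 3.2).* Write $\delta=\delta_S$. We prove that every box $Q$ with $|\delta(Q)|\le4\beta$ is the root of a decomposition of width at most $6\beta$. The theorem is the case $Q=V$. We use induction on the number of used vertices in $Q$. If there are none, then $Q$ is a leaf.

**The center.** Let $W$ be the multiset that contains, for each step of $\delta(Q)$, its end in $Q$. For each $a$, let $x_a$ be a median of $\pi_a$ on $W$ that is attained by a member of $W$. If $W$ is empty, let $x$ be the potential vector of any used vertex of $Q$. For every $\rho>0$, each of the sets $\{f_a>\rho\}$ and $\{f_a<-\rho\}$ then

- (a) contains at most $2\beta$ members of $W$, and
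- (b) misses some used vertex of $Q$.

**The rounds.** Keep this center fixed, and let $Q_0=Q$. As long as $Q_t$ has a used vertex with $\|v\|>0$, perform round $t$ as follows. Apply Lemma 6.1 to $Q_t$, obtaining a peeling with radius $\rho_t$. Let $Z_t$ be the set of at most $\beta$ steps counted in the lemma. For $1\le j\le2k$, define

- the $j$th *slab* as the set of vertices of $Q_t$ with label $j$, and
- the $j$th *remainder* as the set of vertices of $Q_t$ with label greater than $j$.

Each of these sets is a box or is empty. Split $Q_t$ into the first slab and the first remainder, split that remainder into the second slab and the second remainder, and so on. Omit any split in which one part is empty. Let $Q_{t+1}$ be the last remainder.

The radii decrease, so
$$Q_{t+1}=\{v\in Q:\|v\|\le\rho_t\}.$$
Each round removes a used vertex of maximum norm, so the process stops. All used vertices of the final set $Q_t$ have potential vector $x$. Every step strictly raises its own potential, so this set contains both ends of no step of $S$. If it is nonempty, we make it a leaf.

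**The boundaries.** Let $Y$ be a slab or a remainder of round $t$. Consider a step of $\delta(Y)$ with ends $y\in Y$ and $z\notin Y$. There are three cases.

- If $z\notin Q$, then the step belongs to $\delta(Q)$.
- If $z\in Q_t$, then $y$ and $z$ have different labels in round $t$. The step belongs to $Z_t$.
- If $z\in Q\setminus Q_t$, then $t\ge1$ and $\|y\|\le\rho_{t-1}<\|z\|$. So $y\in Q_{t-1}$, and $y$ and $z$ have different labels in round $t-1$. The step belongs to $Z_{t-1}$.

Consequently, $|\delta(Y)|$ is at most $2\beta$ plus the number of members of $W$ in $Y$. This is at most $6\beta$ for a remainder. By (a), it is at most $4\beta$ for a slab. By (b), every slab has fewer used vertices than $Q$, so the induction hypothesis completes the tree below it. □

The decomposition depends on the unknown solution. The algorithm simply considers all boxes at once.

*Proof (of Theorem 3.1).* Let $w=\lfloor6\beta\rfloor$. A *state* is a pair $(Q,R)$, where $Q$ is a box and $R$ is a set of at most $w$ steps, each with exactly one end in $Q$. A *filling* of $(Q,R)$ is a set $S$ of steps such that

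1. every step of $S$ has an end in $Q$;
2. $\delta_S(Q)=R$; and
3. $S$ is balanced at every vertex of $Q$.

Its cost is $\sum_{v\in Q}c_v(S(v))$. The fillings of $(V,\emptyset)$ are exactly the routings.

States $(Q_1,R_1)$ and $(Q_2,R_2)$ *combine* to $(Q,R)$ if

1. $Q_1$ and $Q_2$ partition $Q$;
2. $R_1$ and $R_2$ contain the same steps between $Q_1$ and $Q_2$; and
3. the other steps of $R_1\cup R_2$ form $R$.

We compute values $T(Q,R)$ in order of increasing $|Q|$. The value is the minimum of the following candidates, or $\infty$ if there are none:

- the cost of $R$ itself, if $R$ is a filling of $(Q,R)$;
- $T(Q_1,R_1)+T(Q_2,R_2)$, for every two states that combine to $(Q,R)$.

*Every finite value is the cost of a filling.* Let $S_1$ and $S_2$ be fillings of two states that combine to $(Q,R)$, and put $S=S_1\cup S_2$. A step of $S_2$ with an end in $Q_1$ runs between $Q_1$ and $Q_2$. It therefore belongs to $R_2$, hence to $R_1$, and hence to $S_1$. So $S(v)=S_1(v)$ for every $v\in Q_1$, and symmetrically for $Q_2$. Thus $S$ is a filling of $(Q,R)$, and its cost is the sum of the two costs.

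*The optimum is found.* Let $S^*$ be an optimal routing, with the decomposition given by Theorem 3.2. We claim that every node $Q$ satisfies
$$T\bigl(Q,\delta_{S^*}(Q)\bigr)\le\sum_{v\in Q}c_v(S^*(v)).$$
At a leaf, $\delta_{S^*}(Q)$ contains all steps of $S^*$ with an end in $Q$, so the first candidate gives the bound. At an internal node, the states of the two children combine to the state of the node, and the bound follows by induction. Hence $T(V,\emptyset)$ is the optimum, and backtracking recovers the paths.

There are at most $n^{2k}(km+1)^w=N^{O(k\log k)}$ states. The running time is polynomial in this number. □

## 7 Main Hardness Proof

We show that the width bound cannot be improved and that a common length function is needed. For a vertex set $Q$ of an undirected graph, let $\partial Q$ be the set of vertices of $Q$ that have a neighbor outside $Q$. We use the following standard conversion.

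**Lemma 7.1.** *Suppose that the vertex set of a graph $H$ is partitioned recursively by a binary tree. Suppose that $|\partial Q|\le w$ for every node $Q$, and that every leaf has at most $w$ non-isolated vertices. Then $H$ has treewidth at most $2w$.*

*Proof.* Ignore isolated vertices. Use each leaf as its own bag, and give a node with children $Q_1,Q_2$ the bag $\partial Q_1\cup\partial Q_2$. Each edge lies in the bag of the lowest node that contains both its ends. If $v\in Q'\subseteq Q$ and $v\in\partial Q$, then $v\in\partial Q'$. So the bags containing $v$ form a path going up from its leaf. □

In particular, a routing with a box decomposition of width $w$ forms a graph of treewidth at most $2w$.

*Proof (of Theorem 3.3).* Lubotzky, Phillips and Sarnak [19] construct arbitrarily large connected 6-regular graphs with $n$ vertices, girth $g=\Omega(\log n)$ and second eigenvalue at most $2\sqrt5$. These graphs are expanders, so they have treewidth $\Omega(n)$ [17].

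Orient such a graph along an Euler tour. Cut the tour into $k=O(n/\log n)$ pieces of at most $\lfloor(g-1)/2\rfloor$ arcs each. Each piece is a path, since it is shorter than the girth. It is the unique shortest path between its ends, even in the undirected graph, since another path that is no longer would create a cycle of length less than $g$. As $n=\Omega(k\log k)$, the first claim follows. Lemma 7.1 gives the second. □

*Proof (of Theorem 2.2).* We use the usual two-path encoding of 3-SAT. Create a vertex for each occurrence of a literal, and build two acyclic graphs on these and further vertices.

- $G_1$ has new vertices $a_0,\dots,a_p$, where $p$ is the number of variables. It has two paths from $a_{j-1}$ to $a_j$. One visits all positive occurrences of the $j$th variable, and the other visits all negative ones.
- $G_2$ has new vertices $b_0,\dots,b_q$, where $q$ is the number of clauses. It has a path $b_{j-1},z,b_j$ for each occurrence $z$ in the $j$th clause.

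Let $G=G_1\cup G_2$ have $n$ vertices, with terminal pairs $(a_0,a_p)$ and $(b_0,b_q)$. Number the vertices of $G_i$ consecutively in a topological order. For pair $i$, an arc of $G_i$ has length equal to the difference between the numbers of its ends, and every other arc has length $n$. The shortest paths for pair $i$ are then exactly its paths in $G_i$.

The first path selects the false literals of an assignment. The second path can avoid it if and only if every clause has a true literal. □

## 8 Further Techniques

### 8.1 Graphs Covered by Shortest Paths

*Proof (of Theorem 4.1).* Part 1 follows from Theorem 3.2 and Lemma 7.1, after replacing undirected edges by opposite arcs. The undirected graphs in the proof of Theorem 3.3 show that both parts are tight.

In part 2, every vertex is used, and each potential differs by at most 1 between neighbors. We first prove a vertex version of Lemma 6.1 for integral centers: *some peeling with $\rho<r$ leaves at most $\beta'=12k\,h(k)$ vertices of $Q$ with a neighbor of a different label.*

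Here $r\ge1$. Each path has at most $2r+1\le3r$ vertices in $Q$, so $|Q|\le3rk$. Choose the peeling at random as before. For $v\in Q$, let
$$M^-=\{a:f_a(v)>\rho+1\},\qquad M^+=\{a:f_a(v)>\rho-1\}.$$
If $u$ is $v$ or a neighbor of $v$, then $M^-\subseteq U(u)\subseteq M^+$. So all these vertices have the same upper label, unless the first element of $M^+$ lies outside $M^-$. For fixed $\rho$, this has probability at most $h(|M^+|)-h(|M^-|)$. Integrating as in Lemma 6.1, the average over $\rho$ is at most $2h(k)/r$. The same holds for lower labels. The expected number of vertices counted is therefore at most $3rk\cdot4h(k)/r=\beta'$.

Now repeat the proof of Theorem 3.2 with $\beta'$ in place of $\beta$, with $\partial$ in place of $\delta$, and with $W=\partial Q$. Let $Z_t$ be the set of vertices counted in round $t$. The same three cases give
$$\partial Y\subseteq(W\cap Y)\cup Z_t\cup Z_{t-1},$$
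where $Z_{-1}=\emptyset$. Thus every node $Q$ has $|\partial Q|\le6\beta'$. The vertices of a leaf share one potential vector, so a leaf has at most one vertex on each path. Lemma 7.1 completes the proof. □

### 8.2 Network Design

Here the potentials depend on which arcs are bought, so the algorithm cannot enumerate the boxes. However, arcs can be bought again, so the parts of a solution need not be kept disjoint. It is enough that a narrow decomposition exists.

**Lemma 8.1.** *Every feasible instance of NETWORK DESIGN has an optimal solution and a binary tree that recursively partitions $V$ such that no leaf contains both ends of a used arc, and the $D$ paths cross the boundary of each node at most $w$ times in total. Here $w=O(kD)$, and $w=O(k\log k)$ if every $d_i=1$.*

*Proof.* Take an optimal solution, and let $M$ be the multigraph with $\max_i y_i(e)$ copies of each arc $e$. Put $\ell'=\ell+\varepsilon$, where $\varepsilon=1/(|E(M)|+1)$. For each $i$, reroute demand $i$ along $d_i$ arc-disjoint paths of minimum total $\ell'$-length in $M$, and let $F_i$ be the set of their arcs. These paths also have minimum total $\ell$-length, because $\ell$ is integral. So the new solution is feasible and optimal. If every $d_i=1$, apply Theorem 3.2 to $M$ with lengths $\ell'$.

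In general, $F_i$ is a minimum-cost flow in $M$ with unit capacities. By the optimality conditions for such flows [1], there is a potential $\pi_i$ with
$$\pi_i(v)-\pi_i(u)\ge\ell'(uv)\ \text{ for }uv\in F_i,\qquad \pi_i(v)-\pi_i(u)\le\ell'(uv)\ \text{ for }uv\notin F_i.$$
Define boxes using these potentials, and let a step be one of the $D$ paths together with one of its arcs.

We check Lemma 6.1 in this setting. Each hull still has length at most $2r$. Inequality (3) can fail only because of indices $a\in U(v_j)\setminus U(v_{j-1})$ for which the arc $v_{j-1}v_j$ belongs to $F_a$. Each such index adds at most 1 to $u_j$.

The potential $\pi_a$ increases strictly along each of the $d_a$ paths of $F_a$. So, for fixed $\rho$, at most $d_a$ arcs of $F_a$ cross the level $x_a+\rho$. Each arc of $M$ lies on at most $k$ of the $D$ paths. The sum of the $u_j$ over all hulls therefore grows by at most $kD$. The same holds for lower labels. Hence Lemma 6.1 holds with
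$$\beta=10D\,h(k)+4kD+2D=O(kD).$$
The proof of Theorem 3.2 uses only that lemma and the fact that each step raises its own potential, so it applies unchanged. □

The algorithm adds up partial flows, as in the send-and-split method [12] and in [15].

*Proof (of Theorem 4.2).* A *piece* is an arc $e=uv$ together with a nonzero integer vector $y$ satisfying $0\le y_i\le d_i$. It has

- *cost* $c(e)\max_i y_i+\ell(e)\sum_i\omega_iy_i$;
- *length* $\ell(e)y_i$ for each demand $i$ that has a bound; and
- *imbalance* $+y_i$ at $(u,i)$ and $-y_i$ at $(v,i)$, for each $i$.

Extend these quantities additively to multisets of pieces. Let $w$ be as in Lemma 8.1, and put $B=2(D+w)$. A *state* consists of an imbalance $b:V\times\{1,\dots,k\}\to\mathbb Z$ with $\|b\|_1\le B$ and a vector of lengths within the bounds. There are at most $(2nk+1)^B\Lambda$ states and at most $m2^D$ pieces.

Give the zero state value 0. Give every other state the least cost of a single piece that realizes it, or $\infty$ if there is none. Then, for $m$ rounds, consider every two states whose sum is a state, and lower the value of the sum to the sum of their values if that is smaller. Return the least value of a state with
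$$b(v,i)=d_i\bigl([v=s_i]-[v=t_i]\bigr).$$

Every finite value is the cost of a multiset of pieces that realizes the state. For a returned state, these pieces add up to an integral flow of value $d_i$ for each demand. Deleting cycles gives the required paths and increases no length. Since a maximum of sums is at most the sum of the maxima, the solution costs no more than the pieces.

Conversely, take the solution and tree of Lemma 8.1, and represent each used arc of $G$ by one piece. Associate with a node $Q$ the pieces whose tail lies in $Q$. The steps with tail in $Q$ form at most $D+w$ subpaths, because each subpath starts at a source or just after its path enters $Q$. The imbalance of these pieces thus has norm at most $B$.

At a leaf, at most $w$ steps have their tail in the leaf, so every subset of its pieces has imbalance of norm at most $2w$. We can therefore add the pieces one at a time at each leaf, and then add the results up the tree, passing only through states. There are at most $m$ pieces, so $m$ rounds suffice to reach the optimum. The running time is polynomial in the numbers of states and pieces. □

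## 9 Conclusions

A fixed number of directed shortest paths always admits a narrow decomposition whose parts can be described without knowing the paths. This gives a polynomial-time algorithm for $k$ DISJOINT SHORTEST PATHS for every fixed $k$, and for any other objective that is local at the vertices. Our arguments leave several questions open:

- Can the running time be reduced to $N^{O(k)}$? By Theorem 3.3, a better width bound will not achieve this.
- Does Theorem 4.1 hold for pathwidth?
- Is NETWORK DESIGN polynomial for fixed $D$ when each arc may be bought only once? The width bound still holds, but neither of our two dynamic programs applies.
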